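# Recurrence and quenched diffusion for planar Lorentz gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a particle moving among disjoint convex scatterers in the plane, with uniform bounds on their shapes and separation. We prove that every such Lorentz gas with finite horizon is recurrent and ergodic. For a stationary ergodic random gas whose local horizon has a stretched-exponential moment, we prove almost sure recurrence and a quenched invariance principle with nondegenerate covariance. The density is fixed and need not be small. The proof shows that the trajectory, observed at suitably randomized, nearly perpendicular collisions, is exactly a reversible random walk.

## 1. Results

A *gas* is a countable family of compact convex scatterers in $\mathbb R^2$ with $C^3$ boundaries. We assume throughout that, for some constant $C_*$:

- the curvature satisfies $C_*^{-1}\le\mathcal K\le C_*$ and $|\mathcal K'|\le C_*$;
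- distinct scatterers are at distance at least $C_*^{-1}$.

A particle $X_t$ moves at unit speed outside the scatterers and reflects elastically. Its collision map $T$ preserves the infinite measure $d\mu=\cos\varphi\,dr\,d\varphi$.

For $z\in\mathbb Z^2$, let $h(z)\ge0$ be the supremum of the lengths of segments that meet $z+[0,1]^2$ and meet no scatterer. The gas has *finite horizon* if $h$ is bounded.

**Theorem A.** *Suppose that, for some $\alpha>0$,*
$$\sum_{|z|\le r}\exp(h(z)^\alpha)=O(r^2).\tag{H}$$
*Then $T$ is Poincaré recurrent and ergodic. In particular, every gas with finite horizon is recurrent and ergodic.*

**Theorem B.** *Let the gas be random, with nonrandom $C_*$ and a law that is invariant and ergodic under translations by $\mathbb Z^2$. Suppose that $\mathbb E\exp(h(0)^\alpha)<\infty$ for some $\alpha>0$. Then almost every gas is recurrent and ergodic.*

*Moreover, there is a nonrandom positive definite matrix $\Sigma$ with the following property. For almost every gas, and every absolutely continuous law of the initial position and velocity, $(L^{-1/2}X_{Lt})_{t\ge0}$ converges in law in $C([0,\infty),\mathbb R^2)$, as $L\to\infty$, to Brownian motion with covariance $\Sigma$.*

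Any other lattice may replace $\mathbb Z^2$. Theorem B covers the following examples.

1. All stationary ergodic gases with finite horizon.
2. Independent choices between the blocking and non-blocking cells pictured by Lenci and Troubetzkoy [LT, §3]. The horizon is infinite, but a long free flight needs a long run of non-blocking cells.
3. Unit discs centred at a Matérn hard-core process, or at a $\mathbb Z^2$-ergodic hard-core Gibbs process, with exclusion distance greater than 2 and any positive intensity or activity.

In the third example, a free segment of length $L$ from the unit square leaves one of $O(L)$ long rectangles empty of centres. Each such event has probability $O(e^{-cL})$.

We do not treat corners, overlapping scatterers (hence not the unrestricted Poisson gas), or higher dimensions.

### Previous results

For periodic gases with finite horizon, diffusion was proved by Bunimovich, Sinai and Chernov [BS, BSC], and recurrence by Schmidt [Sc] and Conze [Co]. Dolgopyat, Szász and Varjú [DSV] proved diffusion for periodic gases modified in a bounded region.

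For aperiodic gases, Lenci proved that recurrence implies ergodicity [L1] and is Baire typical [L2]. He conjectured almost sure recurrence for i.i.d. cells [L2, Conjecture 4.1]. Almost sure recurrence was proved for tubes [CLS, LT], and [LT] singles out the planar case as an important open problem. Canestrari and Lenci [CL] prove K-mixing assuming recurrence, and describe recurrence as still largely open. Theorem A settles Lenci's conjecture for uniformly $C^3$ scatterers, with "every" in place of "almost every".

Aimino and Liverani [AL] pose the quenched central limit problem and note that it is open even for tubes. Demers and Liverani [DL] prove loss of memory for a modified dynamics with gates between cells. The known scaling limits for random gases, such as [BBS] and the three-dimensional invariance principle of [LuT], let the density tend to zero. To my knowledge, no central limit theorem, even annealed, was known for a disordered Lorentz gas at fixed density.

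### Method

We construct times at which past and future are exactly independent, given a finite label. A nearly perpendicular collision has a label that is fixed by time reversal. Observing only such labels therefore gives a reversible Markov chain, to which the theory of random conductances applies.

Several ingredients are adapted from earlier work. Cantor rectangles and growth lemmas come from [BSC, Y, CM]. Section 5 is a quantitative form of Sinai's local ergodicity argument [Si, LW]. The random ties of §4 are a symmetric version of a device from Ornstein–Zernike theory [OV]. Section 8 uses the corrector method [KV] and the planar argument of Berger and Biskup [BB].

## 2. Hyperbolic estimates

Fix a gas satisfying (H). Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. Through §5 they depend only on $C_*$. There are two large parameters: $A$, chosen first, and $H_0$, chosen second. We often absorb constants by taking $H_0$ large.

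Identify each scatterer with its centroid, and put
$$H(p)=\max\Big\{H_0,\ \sup_z\big(h(z)+C_0-|p-z|^{1/2}\big)\Big\},\qquad p\in\mathbb R^2 .$$
Choose $C_0=C_0(C_*)$ so that $H(a)$ bounds both the flight length and $|a-b|$ for every flight from $a$ to $b$. We also require $|a-p|\le H(a)$ when $a$ is a nearest centroid to $p$. When $a$ is understood, we write $H=H(a)$.

We have $|H(p)-H(p')|\le|p-p'|^{1/2}$. Hence within $n$ collisions from $a$, the particle travels at most $H(n+1)^3$ and meets only scatterers with $H(b)\le H(n+1)^2$. At most $(H(n+1))^C$ scatterers are reachable. By invariance of $\mu$, a bound on the measure of an event at each reachable scatterer therefore bounds the same event at time $\pm n$, with this extra factor. We call this *shifting* the bound.

### Coordinates and singularities

The collision space is $M=\bigsqcup M_a$, with $M_a=\mathbb T\times[-\pi/2,\pi/2]$. Its coordinates are the direction $\psi$ of the normal and the angle $\varphi$ from the normal to the outgoing velocity. Thus
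$$d\mu=w\,d\psi\,d\varphi,\qquad w=\cos\varphi/\mathcal K.$$
Distances $d$ and lengths $|\cdot|$ refer to $|d\psi|+|d\varphi|$. Time reversal $I(\psi,\varphi)=(\psi,-\varphi)$ preserves $\mu$, and $ITI=T^{-1}$.

Let $\mathcal S$ be the set of points whose flight begins or ends tangentially. Then $T:M\setminus\mathcal S\to M\setminus I\mathcal S$ is a diffeomorphism. Put $\mathcal S^*=\mathcal S\cup I\mathcal S$.

We also use a larger set $\hat{\mathcal S}\supset\mathcal S$. In $M_a$ it consists of the two boundary circles and all rays tangent to a scatterer within distance $H$ of $a$, ignoring obstruction. These rays form at most $CH^2$ curves with slopes in $[-C,-1]$, each joining the two boundary circles.

Encode a tangent direction of slope $U=d\varphi/d\psi\in[0,\infty]$ by $\rho=w/(1+U)$. Let $\tau$ be the flight length, let $J$ be the expansion of this direction, and use the subscript 1 for values at the image. The mirror equation [CM, Chapters 3–4] reads
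$$U_1=1+\frac{w_1}{\tau+\rho},\qquad J=1+\frac{2(\tau+\rho)}{w_1},\qquad \rho_1=\frac{\tau+\rho}{J}.$$
So $U_1\in[1,1+C_*^2]$ and $J\ge\Lambda:=1+2C_*^{-2}$. Set $\lambda=\Lambda^{-1/2}$.

Since $\partial\rho_1/\partial\rho=J^{-2}$, two such directions at points $x,y\in M_a$ with the same next scatterer satisfy
$$\begin{aligned}|\Delta\rho_1|&\le\Lambda^{-2}|\Delta\rho|+C\big(d(x,y)+d(Tx,Ty)\big),\\ |\Delta\log J|&\le|\Delta\log w_1|+C\big(|\Delta\rho|+d(x,y)+d(Tx,Ty)\big).\end{aligned}\tag{2.1}$$
These constants do not depend on the horizon.

A *front* is a nondecreasing $C^1$ curve of length at most $2\pi$ along which $\rho$ is $C_1$-Lipschitz. Take $C_1$ large. Then horizontal circles and segments of slope 1 are fronts. By (2.1), the image of a front is a union of fronts, and $1/J$ is $C$-Lipschitz along each image. An *unstable curve* is a front with slopes in $[1,1+C_*^2]$. Its image under $I$ is a *stable curve*.

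### Letters

A *letter* is a connected component of $M\setminus\mathcal S^*$. The letter of $x$ at time $n$ is the one containing $T^nx$. Any two curves of $\hat{\mathcal S}\cup I\hat{\mathcal S}$ meet a bounded number of times, so $M_a$ contains at most $CH^4$ letters.

A *future set* is a measurable set determined by the letters at times $\ge1$. A *past set* is determined by those at times $\le-1$.

**Lemma 1.** *Points with the same letters at times $-n,\dots,n$ are within distance $C\Lambda^{-n}$.*

*Proof.* The rays from $a$ that meet $b$, ignoring other scatterers, fill the region between two decreasing curves joining the boundary circles. A lift of this region to the universal cover contains every nondecreasing segment whose endpoints it contains. Each letter lies in one such region and in the time reversal of another.

At each time, compare the two points within one lift of their common letter. At time 0 they are joined by a monotone segment, which by time reversal we may assume nondecreasing. The collision map for the two scatterers alone sends it to an increasing curve at least $\Lambda$ times longer. The length of a monotone curve is the distance between its endpoints, so we can repeat this $n$ times. Lifted letters have bounded diameter. ∎

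### Growth

A *family* $\mathcal G$ is a countable collection of fronts $W$ with densities $f_W\ge0$, viewed also as a measure of mass $|\mathcal G|$. Put
$$Z(\mathcal G)=\sum_W H(W)^{-7}\operatorname{var}f_W .$$
Here $H(W)=H(a)$ for $W\subset M_a$, and the variation includes the jumps to zero at the endpoints.

**Lemma 2.** *The image of $\mathcal G$ is a family with $Z(T\mathcal G)\le\theta Z(\mathcal G)+|\mathcal G|$.*

*Proof.* Let $W\subset M_a$ carry the density $f$, and put $\delta=H^{-6}$. In each successive subarc of length $\delta$, cut $W$ at a continuity point where $f$ is at most twice its mean. This adds at most $4\delta^{-1}\int f$ to the variation, and reduces us to $|W|\le2\delta$.

Now $\mathcal S$ divides $W$ into at most $CH^2$ arcs $W_j$. Since $J\le CH/w_1$,
$$c|TW_j|^2\le\int_{TW_j}w\le CH\delta .$$
Thus $|TW_j|\le CH^{-5/2}$, and the same bound holds for the interior variation of $1/J$ on $W_j$.

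At each division point, the next collision becomes tangential from at least one side, and there $1/J\to0$. No arc has two such ends, because its image is short and increasing. Hence $\sup 1/J\le CH^{-5/2}$ on all arcs but at most one, on which $\sup1/J\le\Lambda^{-1}$.

Restriction to a subarc does not increase $\operatorname{var}$. Therefore
$$\sum_j\operatorname{var}(f1_{W_j}/J)\le(\Lambda^{-1}+CH^{-1/2})\operatorname{var}f .$$
The weight $H^{-7}$ changes by a factor $1+O(H^{-1/2})$ in one flight. Take $H_0$ large. ∎

In particular, the images of length measure on a front have $Z\le C$. The $t$-neighbourhood of $\hat{\mathcal S}$ meets an unstable curve in $M_b$ in length at most $CH(b)^2t$. So for a front $W\subset M_a$ and $n\ge1$,
$$\big|\{x\in W:d(T^nx,\mathcal S)<t\}\big|\le CH^9(n+1)^{18}\,t .\tag{2.2}$$
For unstable curves this also holds at $n=0$.

### Invariant manifolds

Define
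$$r^s(x)=\tfrac1{10}\inf_{n\ge0}\lambda^{-n}d(T^nx,\mathcal S),\qquad r^u=r^s\circ I.$$
Summing (2.2) gives, for every unstable curve $W\subset M_a$,
$$\big|\{x\in W:r^s(x)<t\}\big|\le CH^9t .\tag{2.3}$$

We use two standard facts [CM, Chapters 4–5].

**(S1)** If $r^s(x)>0$, there is a stable curve $W^s(x)$ extending a distance $r^s(x)$ on each side of $x$, whose points $y$ satisfy
$$d(T^nx,T^ny)\le\Lambda^{-n}d(x,y)\le\tfrac1{10}\lambda^n d(T^nx,\mathcal S).$$
Letters at times $\ge1$ are constant on it, and these curves neither cross nor branch. We put $W^u(x)=IW^s(Ix)$.

**(S2)** Sliding along the curves $W^s(x)$ from one unstable curve to another is absolutely continuous. Its Jacobian at $x\mapsto y$ is $\prod_{n\ge0}J(T^nx)/J(T^ny)$, with expansions taken along the images of the two curves. The conditional density $f$ of $\mu$ on an unstable manifold satisfies $f(x)/f(y)=\prod_{n<0}J^u(T^ny)/J^u(T^nx)$, where $J^u$ is the expansion along unstable manifolds.

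The proofs use neither compactness of the table nor an upper bound on $\tau$. One approximates $W^s(x)$ by the level curve of $\psi\circ T^n$, which continues until it or one of its first $n$ images meets $\mathcal S$. Sliding along these level curves gives injective maps whose derivatives converge uniformly to the stated product. The density formula then follows from invariance of $\mu$.

By (2.1) and (S1), the $n$th factor of the Jacobian is $\exp O(\lambda^n)$. So **these holonomies have Jacobians in $[C^{-1},C]$**, as do their time reversals.

**Lemma 3.** *For a future set $F$ and an unstable curve $W\subset M_a$,*
$$|W\cap F|\le CH^9\mu(F\cap M_a)^{1/3}.$$

*Proof.* Let $Y=\{x\in W\cap F:r^s(x)\ge t\}$. For $x\in Y$, the curve $W^s(x)$ lies in $F\cap\{w\ge ct\}$. It crosses the lines $\varphi-\psi=v$ for an interval of $v$ of length $2t$. Holonomy to these lines and Fubini's theorem give $\mu(F\cap M_a)\ge ct^2|Y|$. Add (2.3) and take $t=\mu(F\cap M_a)^{1/3}$, or let $t\to0$ if this measure is zero. ∎

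## 3. Rectangles and cuts

Put $k(a)=\lceil A\log H(a)\rceil$, and write $k(x)=k(a)$ for $x\in M_a$. For $H_0$ large, $k$ changes by at most 1 in one flight.

The *depth* $\ell(x)$ is the least $r\ge0$ such that every point with the same letters as $x$ at times $-r,\dots,r$ is at distance at least $\lambda^r$ from $\mathcal S^*$. The event $\{\ell>r\}$ is determined by those letters. By Lemma 1,
$$\ell(x)>r\ \Longrightarrow\ d(x,\mathcal S^*)\le C\lambda^r,\qquad\text{so}\qquad\mu(M_a\cap\{\ell>r\})\le CH^2\lambda^r.\tag{3.1}$$

The *label* of $x$ is its word of letters at times $-k(x),\dots,k(x)$. Call $x$ *sealed* if
$$\ell(T^jx)\le|j|+k(x)\quad\text{for all }j\in\mathbb Z .$$
Shifting (3.1) shows that the unsealed points of $M_a$ have measure at most $H^C\lambda^{k(a)}$.

Let $R_i$ be the set of sealed points with label $i$. The *past* of such a point is its sequence of letters at times $\le k$. Its *future* is the sequence at times $\ge-k$.

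**Lemma 4.** *For $x,y\in R_i$, exactly one point of $R_i$ has the past of $x$ and the future of $y$. For $x\in R_i$ and $n>0$, the future of $x$ determines the label of $T^nx$ and whether $T^nx$ is sealed. The past does the same for $n<0$.*

*Proof.* We have $d(x,y)\le C\lambda^{2k}$, while $r^u(x),r^s(y)\ge\lambda^k/10$. So $W^u(x)$ and $W^s(y)$ meet at a point $x'$ within $C\lambda^{2k}$ of $x$. This point has the required past and future, and it is unique by Lemma 1.

For $j\ge0$, the condition $\ell(T^jx')\le j+k$ involves only letters at times $\ge-k$, so it is inherited from $y$. For $j\le0$ it is inherited from $x$. Thus $x'\in R_i$.

For $n>0$ we have $n+k(T^nx)\ge k(x)$. So the conditions for $T^nx$ to be sealed hold automatically at negative times. The depths at nonnegative times are determined by the future. So is the label of $T^nx$, since $n-k(T^nx)\ge-k(x)$. ∎

A label $i$ on $a$ is a *state* if
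$$\mu(R_i)\ge\exp(-\log^3H(a)).$$
There are at most $\exp(CA\log^2H)$ labels on $a$. Hence the rectangles $R_i$ on $a$ whose labels are not states have total measure at most $\exp(-\frac12\log^3H)$.

Time $n$ is a *cut* for $x$ if $T^nx$ is sealed and its label is a state. All these definitions are symmetric under time reversal.

**Lemma 5.** *Outside a subset of $M_a$ of measure $H^Ce^{-cn^{1/4}}$, there are at least $cn^{1/4}$ cuts in $[1,n]$.*

*Proof.* Let $B_s$ be the set of $x$ for which one of the following holds:

- $\ell(T^jx)>|j|+k(x)$ for some $j$ with $2|j|+k(x)=s$;
- $s=k(x)$ and the label of $x$ is not a state.

Time 0 is a cut unless $x\in\bigcup_sB_s$. The set $B_s$ is determined by the letters at times $-s,\dots,s$. If it meets $M_b$, then $H_0\le H(b)\le e^{s/A}$, and the preceding bounds give $\mu(B_s\cap M_b)\le(sH(b))^C\lambda^{s/2}$.

Shifting, and taking $A$ and then $H_0$ large, we obtain for every $b$
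$$\mu(M_b\cap B_s)\le\lambda^{s/4},\qquad H(b)^{48}\mu(M_b\cap T^{-s-1}B_s)\le\lambda^{s/4}.$$
Since $T^{-s-1}B_s$ is a future set, Lemma 3 gives, for every family of unstable curves,
$$\mathcal G(T^{-s-1}B_s)\le C\lambda^{s/12}Z(\mathcal G).\tag{3.2}$$

We may assume $n$ large. Put $g=\lfloor\sqrt n/2\rfloor$, $t_j=4gj$, and
$$E_j=\bigcup_{s\le g}T^{-t_j}B_s,\qquad1\le j\le g.$$
Let $\mathcal G_0$ be length measure on a horizontal circle in $M_a$, and let $D$ be an intersection of some of $E_1,\dots,E_{j-1}$.

At time $t_{j-1}+g+1$, the image of $\mathcal G_0|_D$ consists of whole curves from the image of $\mathcal G_0$, so it has $Z\le C$. By Lemma 2, at all times $\ge t_j-g-1$ it has $Z\le C(\theta^g+\mathcal G_0(D))$. Summing (3.2) over $A\log H_0\le s\le g$ gives
$$\mathcal G_0(D\cap E_j)\le\tfrac12\big(\mathcal G_0(D)+\theta^g\big).$$
Thus any $m$ specified events $E_j$ occur together with measure at most $C(2^{-m}+\theta^g)$. Integrating over the circles gives the same bound for $\mu|_{M_a}$.

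Choose $\lfloor\sqrt g\rfloor$ disjoint groups of $\lfloor\sqrt g\rfloor$ indices. Outside measure $Ce^{-c\sqrt g}$, each group contains an index $j$ for which $E_j$ fails. Then $t_j$ is a cut unless $T^{t_j}x\in B_s$ for some $s>g$. By shifting, this last possibility has total measure at most $(Hn)^C\lambda^{g/4}$. ∎

In particular, almost every orbit has infinitely many cuts in both time directions.

**Lemma 6.** *Each scatterer $a$ carries a state $o(a)$ with $IR_{o(a)}=R_{o(a)}$.*

*Proof.* First, if $d(Tx,I\mathcal S)<t$ and $x\in M_b$, then $d(x,\mathcal S)\le C(H(b)t)^{1/2}$. Indeed, along a shortest segment from $Tx$ to $I\mathcal S$, the incoming line moves by at most $CH(b)t$ near $b$. Its starting point on $b$ therefore moves by at most $C(H(b)t)^{1/2}$, and the preimages accumulate on $\mathcal S$.

Combine this with (2.2) and (3.1). On a horizontal circle in $M_a$ with $|\varphi|\le1$, the set where $\ell(T^jx)>|j|+k$ has length at most
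$$(H(|j|+1))^C\lambda^{(|j|+k)/2}.$$
For $j=0$ this follows from transversality, and for $j<0$ from time reversal. For $A$ large, the unsealed points of the circle therefore have length at most 1.

The singularities of $T^{k+1}$ and $T^{-1}$ inside $M_a$ lie on at most $K=\exp(CA\log^2H)$ curves, with slopes at least 1 in absolute value. This is because each pullback from $M_b$ divides a decreasing curve into at most $CH(b)^2$ pieces. So, for $\psi$ outside a set of length 1, the segment $\{\psi\}\times[-c/K,c/K]$ avoids these curves.

On such a segment, $x$ and $Ix$ have the same letters at times $0,\dots,k$. Applying $I$, they have the same label. Thus the sealed points with symmetric labels have measure at least $c/K>\exp(-\frac12\log^3H)$. One of these labels must be a state. ∎

To make the choice of $o(a)$ measurable and translation covariant, fix a dense sequence in $\mathbb T\times(-\pi/2,\pi/2)$. Take the first term whose label in $M_a$ is a symmetric state.

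## 4. Exact renewals

A *block* records the letters between two consecutive cuts, together with the labels at both cuts. For a string $\beta=b_1\cdots b_r$ of blocks, let $m(\beta)$ be the measure of the points that have a cut at time 0 followed by these blocks. For the empty string at state $i$, put $m=\mu(R_i)$. By invariance of $\mu$, time 0 may equally be placed at any junction of the string.

For $r\ge2$ and $m(\beta)>0$, define
$$\kappa(\beta)=\frac{m(b_1\cdots b_r)\,m(b_2\cdots b_{r-1})}{m(b_1\cdots b_{r-1})\,m(b_2\cdots b_r)} .$$
Both $m$ and $\kappa$ are invariant under time reversal. We claim that
$$|\log\kappa(\beta)|\le\varepsilon_r:=C\lambda^{r/2}.\tag{4.1}$$

Place time 0 between $b_1$ and $b_2$, at state $i$. By Lemma 4, points of $R_i$ are pairs $(\xi,\zeta)$ of a past and a future. By (S2), $\mu|_{R_i}$ has a positive density $\mathsf D$ with respect to a product measure, and
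$$\frac{\mathsf D(\xi,\zeta)\mathsf D(\xi',\zeta')}{\mathsf D(\xi,\zeta')\mathsf D(\xi',\zeta)}=\prod_{n\in\mathbb Z}\frac{J^u(T^n(\xi,\zeta'))\,J^u(T^n(\xi',\zeta))}{J^u(T^n(\xi,\zeta))\,J^u(T^n(\xi',\zeta'))}.$$

Two points of a rectangle with the same future are within $C\Lambda^{-n-k}$ of each other at time $n\ge0$, and at least $\lambda^{n+k}$ from $\mathcal S^*$. By (2.1), their values of $\log J^u$ at time $n$ differ by at most $C\lambda^n$. The same holds at time $-n<0$ for points with the same past.

Suppose that $\zeta,\zeta'$ both begin with $b_2\cdots b_{r-1}$, which ends at a cut at time $t\ge r-2$. For $n\ge t/2$, pair the factors with the same future. For $n<t/2$, pair those with the same past, and apply the estimate in the rectangle at time $t$. The product is then $\exp O(\lambda^{t/2})$.

Now integrate over $\xi$ ending in $b_1$, all $\xi'$, $\zeta$ beginning with $b_2\cdots b_r$, and $\zeta'$ beginning with $b_2\cdots b_{r-1}$. This proves (4.1).

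We next add randomness, without changing the trajectory. Given the orbit, *tie* each interval $\beta$ of $r\ge2$ consecutive blocks, independently, with probability
$$1-e^{-\varepsilon_r}/\kappa(\beta)\ \in\ [0,\,1-e^{-2\varepsilon_r}].$$
Let $\hat\mu$ be the resulting measure on orbits with ties. It is invariant under the time shift and under time reversal.

A cut is a *renewal* if no tied interval contains both adjacent blocks. Put $\vartheta=\exp(-\sum_{r\ge2}(r-1)\varepsilon_r)>0$.

**Lemma 7.** *The event of a renewal at time 0 with state $i$ has measure $\nu(i)=\vartheta\mu(R_i)$. Given this event, the blocks and ties before time 0 are independent of those after it. Moreover,*
$$\hat\mu\big(M_a;\ \text{no renewal in }[1,n]\big)\le H^Ce^{-cn^{1/8}}.\tag{4.2}$$

*Proof.* Let $\beta^-,\beta^+$ be strings of $n$ blocks, of positive measure, meeting at state $i$. Their concatenation has positive measure by the product structure. Telescoping gives
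$$m(\beta^-\beta^+)=\frac{m(\beta^-)m(\beta^+)}{\mu(R_i)}\prod_\beta\kappa(\beta),$$
where $\beta$ runs over the intervals that straddle the junction. Requiring these intervals to be untied replaces each $\kappa(\beta)$ by $e^{-\varepsilon_r}$, which depends only on its length. Ties within either half depend only on that half.

Let $n\to\infty$. On the renewal event, $\hat\mu$ equals $\vartheta/\mu(R_i)$ times the product of the past and future marginals of $\hat\mu|_{R_i}$. This proves the first two assertions.

Given $m$ consecutive cuts, choose $c\sqrt m$ of them, at least $2\sqrt m$ blocks apart. The probability that a tie longer than $\sqrt m$ straddles one of them is at most $Ce^{-c\sqrt m}$. Each avoids all shorter ties with probability at least $\vartheta^2$, independently of the others. Now (4.2) follows from Lemma 5. ∎

Let $q(i,j)$ be the measure of a renewal at time 0 with state $i$, followed by a next renewal with state $j$. By Lemma 7 and shift invariance, the successive renewal states form a Markov chain with transition probabilities $P(i,j)=q(i,j)/\nu(i)$ and invariant measure $\nu$.

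Given the orbit, two consecutive cuts are both renewals with probability at least $\vartheta^4$. Hence
$$\mu(\text{cut at time 0 with state }i,\text{ next cut with state }j)\le Cq(i,j).\tag{4.3}$$

## 5. Quantitative connectivity

**Lemma 8.** *Let $0<\eta\le1/H(a)$. Let $F$ be a future set and $G$ a past set, with*
$$\mu(M_a\cap(F\triangle G))\le\exp(-\log^3(1/\eta)).$$
*Then $\mu(M_a\cap F)\le\eta$ or $\mu(M_a\setminus F)\le\eta$.*

*Proof.* **Step 1: short manifolds are rare away from early singularities.** For an integer $n_0$, put $\mathcal S^+=\bigcup_{0\le n<n_0}T^{-n}\hat{\mathcal S}$ and $\mathcal S^-=I\mathcal S^+$. We claim that every unstable curve $W\subset M_a$ satisfies
$$\big|\{x\in W:r^s(x)<t,\ d(x,\mathcal S^+)\ge C_2t\}\big|\le CH^9\theta^{n_0}t\tag{5.1}$$
for a suitable constant $C_2$.

Indeed, if $d(x,\mathcal S^+)\ge C_2t$, the open segment of slope 1 and half-length $C_2t$ centred at $x$ avoids $\mathcal S^+$. For $n<n_0$, its $n$th image is an unstable curve that avoids $\hat{\mathcal S}$ and extends at least $C_2t$ on each side of $T^nx$. The curves of $\hat{\mathcal S}$ are decreasing and join the boundary circles, so $d(T^nx,\mathcal S)\ge10t$ if $C_2$ is large. Only times $n\ge n_0$ can therefore cause $r^s(x)<t$. Summing (2.2) over these times gives (5.1).

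Put $\epsilon=\eta^2$, and choose $n_0\le C\log(1/\eta)$ with $H^{19}\theta^{n_0}\le\epsilon^2$. Counting pieces as in Lemma 6, $\mathcal S^+\cap M_a$ consists of the boundary circles and at most $K=\exp(C\log^2(1/\eta))$ curves with slopes in $[-C,-1]$. Set
$$\bar\delta=\epsilon^2/K^2,\qquad\delta=H^{-10}\bar\delta .$$
For $H_0$ large, the hypothesis gives $\mu(M_a\cap(F\triangle G))\le\epsilon^3\delta^3$.

**Step 2: a local dichotomy.** Suppose $d(x,\mathcal S^-)\ge C_3\bar\delta$, with $C_3$ large. We claim that $G$ occupies a fraction at most $\epsilon$, or at least $1-\epsilon$, of the area of the ball $B(x,\delta)$.

Use coordinates $(u,v)=(\varphi+\psi,\varphi-\psi)$ centred at $x$. Balls are squares, unstable curves are graphs over $u$, and the segments $u=\text{const}$ are stable curves. Call $y$ *long* if $r^u(y)\ge3\bar\delta$. By the time reversal of (5.1), on each such segment in $B(x,10\bar\delta)$ the points that are not long have length at most $C\epsilon^2\delta$.

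Suppose the claim fails. Then some segment $u=\text{const}$ in $B(x,\delta)$ contains long points of $G$ of total length at least $\epsilon\delta$. Their unstable manifolds, restricted to $|u|\le\bar\delta$, lie in $G$.

Since $w\ge\delta$ in $B(x,10\bar\delta)$, the set $F\triangle G$ has area at most $\epsilon^3\delta^2$ there. By bounded holonomy and Fubini's theorem, one of these manifolds, $W$, satisfies $|W\setminus F|\le\delta$. In the same way we find an unstable manifold $W'\subset G^c$ over $|u|\le\bar\delta$, passing through $B(x,\delta)$, with $|W'\cap F|\le\delta$.

At $u=0$ the gap between $W$ and $W'$ is at most $4\delta$. For any other $u$, the long points in the gap slide along their unstable manifolds into the gap at $u=0$. By bounded holonomy, the gap is therefore at most $C\delta$ everywhere.

By (2.3), the points of $W$ with $r^s<C\delta$ have length at most $CH^9\delta\le\bar\delta/4$. So the middle half of $W$ contains a subset of $F$, of length at least $\bar\delta/2$, whose stable manifolds cross $W'$. This gives $|W'\cap F|\ge c\bar\delta>\delta$, a contradiction.

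**Step 3: conclusion.** By time reversal, the same dichotomy holds for $F$ when $d(x,\mathcal S^+)\ge C_3\bar\delta$. Hence the fraction of $B(x,\delta)$ occupied by $F$ lies in $[0,2\epsilon]\cup[1-2\epsilon,1]$, unless $x$ is within $C_3\bar\delta$ of both $\mathcal S^+$ and $\mathcal S^-$.

By transversality, these exceptional points lie in two boundary strips of width $C_3\bar\delta$ and at most $CK^2$ balls of radius $C\bar\delta$. Between the strips, take all horizontal circles and full vertical segments that avoid the balls. Their union is connected and omits area at most $CK^2\bar\delta\le\epsilon$.

The fraction is continuous in $x$, so on this union it stays in one of the two intervals. Integrating, $F$ or its complement has measure at most $C\epsilon\le\eta$ in $M_a$. ∎

Put $Q(a)=\exp(\log^{13}H(a))$.

**Lemma 9.** *Any two states on scatterers within $10H(a)$ of $a$ are joined by a path of states within $H(a)^5$ of $a$, each step of which satisfies $\max\{q(i,j),q(j,i)\}\ge1/Q(a)$.*

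*Proof.* Put $n=\lceil H\rceil$, $\eta=\exp(-\log^4H)$ and $\eta'=\exp(-\log^{12}H)$. There are at most $\exp(\log^3H)$ states within $H^5$ of $a$, and all have $k\le n$. Join two of them when the stated inequality holds. Let $i_0,i_1$ be the given states, and let $\mathcal C$ be the component of $i_0$.

Define an *approximate cut* like a cut, but impose the sealing conditions only for $|j|\le n$. Let $F$ be the event that there is an approximate cut with state in $\mathcal C$ at some time in $[4n,5n]$. Define $G$ likewise, using $[-5n,-4n]$. Then $F$ is a future set and $G$ is a past set.

Call $b$ *near* if $|b-a|\le11H$. Then $H/2\le H(b)\le2H$, and orbits from $b$ stay within $H^5$ of $a$ during $[-6n,6n]$. Let $E$ be the event that at least one of the following occurs:

- some approximate cut in $[-6n,6n]$ is not a cut;
- $[4n+1,5n]$ or $[-5n,-4n]$ contains no cut;
- two consecutive cuts in $[-6n,6n]$ have states $i,j$ with $q(i,j)<1/Q(a)$.

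Shifting (3.1), Lemma 5 and (4.3) gives $\mu(E\cap M_b)\le\eta'$ for near $b$. Outside $E$, either all cuts in $[-6n,6n]$ have states in $\mathcal C$, or none do. Thus
$$1_G(x)=1_F(x)=1_F(Tx)\qquad(x\in M_b\setminus E).$$

By Lemma 8, each near scatterer is either *full* or *empty*: $F$ fills $M_b$, or misses it, up to measure $\eta$. The flights from a given full scatterer to a given empty one have measure at most $3\eta$.

Suppose that $b$ is full and $b'$ is empty, with both within $10H$ of $a$. Recall that $\mu$ is the standard measure on oriented lines. The lines meeting first $b$ and then $b'$ have measure at least $c/H$. Between $b$ and $b'$, each contains a flight from a full near scatterer to an empty one. There are at most $CH^4$ such pairs, so $c/H\le CH^4\eta$. This is false for $H_0$ large.

Both $R_{i_0}$ and $R_{i_1}$ have measure greater than $2\eta$. Since $R_{i_0}\setminus E\subset F$, the scatterer of $i_0$ is full. So the scatterer of $i_1$ is full, and $R_{i_1}$ meets $F\setminus E$. Hence $i_1\in\mathcal C$. ∎

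## 6. The reversible walk

From now on, constants may also depend on $A$, $H_0$ and $\alpha$. Put
$$\Theta(p)=100+\sum_z\frac{\exp(h(z)^\alpha)}{(1+|p-z|)^3}.$$
The definitions and (H) give
$$\Theta(p')\le\Theta(p)(1+|p-p'|)^3,\qquad H(p)\le C(\log\Theta(p))^{1/\alpha},\qquad\sum_{|a|\le r}\Theta(a)=O(r^2).\tag{6.1}$$

Call a function of $a$ *moderate* if it is at most $\exp((\log\log\Theta(a))^C)$. Such a function is at most $C_\epsilon\Theta(a)^\epsilon$ for every $\epsilon>0$. The functions $H$ and $Q$ are moderate. So are powers of moderate functions, and their maxima over balls of moderate radius.

A *stop on $a$* is a renewal with the symmetric state $o(a)$. Define
$$\gamma(a,b)=\hat\mu(\text{stop on }a\text{ at time }0,\ \text{next stop on }b).$$
Let $\sigma$ be the physical time until the next stop.

**Theorem C.** *For every gas satisfying (H), there is a moderate function $N\ge H$ such that the following hold.*

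*(i) Almost every orbit has infinitely many stops in both directions, and $\gamma(a,b)=\gamma(b,a)$. Given the blocks and ties up to a stop, the scatterers $Y_0,Y_1,\dots$ of that stop and the following ones form the random walk with conductances $\gamma$.*

*(ii) For every $p\ge1$,*
$$\int_{\text{stop on }a}\sigma^p\,d\hat\mu+\sum_b\gamma(a,b)|a-b|^p\le C_pN(a)^p .$$

*(iii) If $|a-b|\le10H(a)$, then $a$ and $b$ are joined by a path within distance $N(a)$ of $a$ whose edges all have conductance at least $1/N(a)$.*

*Proof.* We first show that, for all $n$ above a moderate function of $a$,
$$\hat\mu\big(M_a;\ \text{no stop in }[1,n]\big)\le e^{-n^{1/20}}.\tag{6.2}$$

Let $D$ be the set of states, other than the $o(b)$, on scatterers reachable from $a$ within $n$ collisions. Let $\bar Q$ be the maximum of $Q(b)^2$ over these scatterers. Since $\nu$ is invariant for $P$, every function $f$ supported on $D$ satisfies
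$$\mathcal E(f):=\langle f,(1-P)f\rangle_\nu=\tfrac12\sum_{i,j}q(i,j)(f(i)-f(j))^2 .$$

By Lemma 9, each state on $b$ is joined to $o(b)$, where $f$ vanishes. The path has at most $\exp(\log^3H(b))$ steps and stays within $H(b)^5$ of $b$. Applying Cauchy–Schwarz along these paths and summing gives $\|f\|_\nu^2\le\bar Q\,\mathcal E(f)$. Since $\|Pf\|_\nu\le\|f\|_\nu$, it follows that
$$\big\|\tfrac12(1+P)f\big\|_\nu^2\le\|f\|_\nu^2-\tfrac12\mathcal E(f)\le\Big(1-\frac1{2\bar Q}\Big)\|f\|_\nu^2 .$$

The lazy chain $\frac12(1+P)$ stays in $D$ for $m$ steps with at least the probability that $P$ does. Starting from $\nu$, the measure of $P$-paths staying in $D$ for $m$ steps is therefore at most $\nu(D)e^{-m/(4\bar Q)}$.

Shifting (4.2) shows that there are at least $c\sqrt n$ renewals in $[1,n]$, outside measure $(Hn)^Ce^{-cn^{1/16}}$. Summing over the time of the first renewal, we bound the left side of (6.2) by
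$$(Hn)^C\big(e^{-cn^{1/16}}+e^{-c\sqrt n/\bar Q}\big).$$
By (6.1), $\log\bar Q\le C(\log\log(n\Theta(a)))^{13}$. So $\bar Q\le n^{1/4}$ once $n$ exceeds a moderate function. This proves (6.2).

**Proof of (i) and (ii).** By (6.2) and time reversal, there are infinitely many stops in both directions. The Markov property follows from Lemma 7.

Time reversal fixes every $o(a)$. It thus identifies the event defining $\gamma(a,b)$ with the event of a stop on $a$ at time 0 whose previous stop is on $b$. Moving the time origin to that previous stop gives $\gamma(b,a)$.

Assertion (ii) follows from (6.2), since $n$ flights have total length at most $H(n+1)^3$.

**Proof of (iii).** Take the path of states from $o(a)$ to $o(b)$ given by Lemma 9. Choose a moderate $n\ge Q(a)$ so large that, at every state $i$ on this path, (6.2) applies and $e^{-n^{1/20}}\le\nu(i)/2$.

Given a renewal at time 0 with state $i$, there is then a stop in $[0,n]$ with probability at least $1/2$. So for some scatterer $i^+$, the first stop in $[0,n]$ is on $i^+$ with probability at least $n^{-C}$. Define $i^-$ likewise from the last stop in $[-n,0]$. Both lie within $n^C$ of $a$. If $i=o(a')$, then $i^\pm=a'$.

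Let $i,j$ be on the path. Consider orbits with a renewal $i$ at time 0, last stop in $[-n,0]$ on $i^-$, next renewal $j$, and first stop at or after that renewal on $j^+$. By Lemma 7, these orbits have measure at least $q(i,j)n^{-C}$. The two stops are consecutive, and moving the time origin to the first is at most $(n+1)$-to-one. Hence
$$\gamma(i^-,j^+)\ge q(i,j)n^{-C}.$$
Likewise $\gamma(i^-,i^+)\ge\nu(i)n^{-C}$ when $i$ is not one of the $o(a')$.

Since $\gamma$ is symmetric, the scatterers $i^\pm$ connect $a$ to $b$ through edges of conductance at least $n^{-C}$. ∎

## 7. Proof of Theorem A

Let $f_R(a)=\max\{0,\,1-\log^+|a|/\log R\}$. By Theorem C(ii) and (6.1),
$$\sum_{a,b}\gamma(a,b)(f_R(a)-f_R(b))^2\le\frac C{\log^2R}\sum_{|a|\le R}\frac{\Theta(a)}{1+|a|^2}=O\Big(\frac1{\log R}\Big).$$
The functions $f_R$ have finite support and tend pointwise to 1. The network is connected by Theorem C(iii). By Dirichlet's principle [LP, Chapter 2], the walk is recurrent.

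Thus almost every orbit stops on every scatterer infinitely often, in both time directions. Since each $M_a$ has finite measure, $T$ is Poincaré recurrent.

By Lemma 7, the stops on a fixed scatterer divide the blocks and ties into independent, identically distributed pieces. By Lemma 1, these pieces determine the orbit. So the return map to these stops is a Bernoulli shift, and every invariant function is almost everywhere constant on them. Almost every orbit contains such a stop. Hence the shift on orbits with ties is ergodic, and so is $T$. ∎

## 8. Proof of Theorem B

By the ergodic theorem, (H) holds almost surely, so Theorems A and C apply. All our constructions commute with lattice translations.

Put $\square=[0,1)^2$. Let $a_z$ be the centroid nearest to $z\in\mathbb Z^2$, with ties broken lexicographically. We have $\mathbb E\Theta(0)<\infty$ and $|a_0|\le h(0)+C$. Hence $N(a_0)$ and $\sum_{a\in\square}N(a)$ have moments of all orders.

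### The corrector

On translation-covariant functions of the gas and a pair of scatterers, use the Hilbert norm
$$\|F\|^2=\mathbb E\sum_{a\in\square}\sum_b\gamma(a,b)|F(a,b)|^2 .$$
The function $b-a$ has finite norm by Theorem C(ii). Let $-\chi$ be its orthogonal projection onto the closure of the gradients $f(b)-f(a)$, where $f$ is bounded, covariant and $\mathbb R^2$-valued.

Passing to an almost surely convergent sequence of gradients and using connectedness, we can write $\chi(a,b)=\chi(b)-\chi(a)$, with $\chi(a_0)=0$. Put $\Phi(a)=a+\chi(a)$. Orthogonality, stationarity and the symmetry of $\gamma$ give
$$\sum_b\gamma(a,b)(\Phi(b)-\Phi(a))=0\quad\text{for all }a.$$
Thus $\Phi(Y_n)$ is a martingale.

**Lemma 10.** *Almost surely, $\max_{|a|\le n}|\chi(a)|=o(n)$.*

*Proof.* **Increments.** Put
$$G_z=\max\{|\chi(b)-\chi(a_z)|:|b-a_z|\le10H(a_z)\}.$$
This maximum includes $a_{z'}$ for each lattice neighbour $z'$ of $z$, and every centroid within distance 1 of $z$. By Theorem C(iii) and Cauchy–Schwarz,
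$$G_0^2\le CN(a_0)^C\sum_a(1+|a|)^{-3}\sum_b\gamma(a,b)|\chi(b)-\chi(a)|^2 .$$
The double sum has expectation at most $C\|\chi\|^2$. Hölder's inequality gives $\|G_0\|_{L^{3/2}}\le C\|\chi\|$.

The same inequality applies to $\chi$ minus any gradient of a bounded covariant function. So for a coordinate vector $e$, the increment $\chi(a_e)-\chi(a_0)$ is an $L^1$ limit of coboundaries for the shift by $e$. Birkhoff's theorem gives
$$\chi(a_{je})=o(|j|)\qquad(|j|\to\infty).\tag{8.1}$$

The stationary variables $G^*_z=\sum_{z'}(1+|z'|)^{-3}G_{z+z'}$ belong to $L^{3/2}$. Hence $G^*_{je}=o(|j|^{2/3})$ by Borel–Cantelli. Summing increments along a lattice path gives
$$|\chi(b)-\chi(a_z)|\le C(1+|b-z|)^3G^*_z .\tag{8.2}$$

**A grid on which the corrector is small.** Fix $\epsilon>0$. Let $K(z)$ be the supremum of $|\chi(b)-\chi(a_z)|-\epsilon n$ over all $n\ge1$ and all centroids $b$ that satisfy $|b-z|\le10n$ and lie within $n^{1/10}$ of the horizontal or vertical line through $z$. The field $K$ is stationary. It is almost surely finite by (8.1) and (8.2), because $3/10+2/3<1$.

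Choose an integer $K_0\ge K(0)$, and call $z$ *good* if $K(z)\le K_0$. By Birkhoff's theorem, the good points have a positive density on each coordinate half-axis. Their gaps within distance $3n$ of the origin are therefore $o(n)$.

Draw vertical lines through the good points of the horizontal axis, and horizontal lines through those of the vertical axis. Let $\Gamma_n$ be the set of centroids in $[-2n,2n]^2$ within $n^{1/10}$ of this grid. By (8.1), $|\chi|\le2\epsilon n$ on $\Gamma_n$ for large $n$.

**The maximum principle.** Let $a\in[-n,n]^2\setminus\Gamma_n$. Let $D$ be the set of centroids outside $\Gamma_n$ in the grid cell containing $a$. This cell has diameter $o(n)$, uniformly in $a$. If $S$ is the exit time of the walk from the finite set $D$, optional stopping gives
$$\chi(a)=E_a[Y_S-a+\chi(Y_S)].$$
An exit by a jump of length at most $n^{1/10}$ lands in $\Gamma_n$ and in the same cell. Such exits contribute at most $2\epsilon n+o(n)$.

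By (6.1), $N=n^{o(1)}$ uniformly on $[-3n,3n]^2$. By Theorem C(iii), the effective resistance from any $b\in D$ to $D^c$ is then at most $|D|n^{o(1)}\le n^3$. So the expected number of jumps from $b$ to $b'$ up to time $S$ is at most $n^3\gamma(b,b')$. By (8.2), exits by longer jumps contribute at most
$$C(1+G^*_0)\,n^3\sum_{b\in D}\ \sum_{|b'-b|>n^{1/10}}\gamma(b,b')(n+|b'-b|)^3 .$$
This tends to zero by Theorem C(ii) with $p$ large. Since $\epsilon$ was arbitrary, the lemma follows. ∎

### The limit

Restrict $\mathbb P(d\omega)\,\hat\mu_\omega$ to orbits with a stop at time 0 on a scatterer in $\square$, and normalize it to a probability measure $\mathbb Q$. Moving to the next stop and translating its centroid back to $\square$ preserves $\mathbb Q$. This transformation is ergodic. Indeed, by §7 an invariant function is constant for almost every fixed gas, and that constant is a translation-invariant function of the gas.

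Set
$$\Sigma_0=E_{\mathbb Q}\big[(\Phi(Y_1)-\Phi(Y_0))^{\otimes2}\big].$$
By the ergodic theorem, the averaged conditional covariances of the increments of $\Phi(Y_n)$ converge almost surely to $\Sigma_0$, and the conditional Lindeberg condition holds. The martingale functional central limit theorem [HH] therefore applies, for almost every gas and every starting scatterer.

By Lemma 10, for every $\epsilon>0$ we have $|\chi(a)|\le\epsilon|\Phi(a)|+C_{\epsilon,\omega}$. Hence $n^{-1/2}Y_{\lfloor nt\rfloor}$ also converges to Brownian motion with covariance $\Sigma_0$.

If $e\cdot\Sigma_0e=0$ for a vector $e$, then $e\cdot\Phi$ is constant on the connected network. By Lemma 10 this forces $e=0$. So $\Sigma_0$ is positive definite.

Let $t_n$ be the physical time of the $n$th stop. Since $E_{\mathbb Q}\sigma^2<\infty$, almost surely
$$t_n/n\to E_{\mathbb Q}\sigma\in(0,\infty),\qquad\max_{j\le n}(t_{j+1}-t_j)=o(\sqrt n).$$
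For almost every gas, these limits hold $\hat\mu$-almost everywhere. The particle has unit speed and $|X_{t_n}-Y_n|\le C$. A time change gives the invariance principle for trajectories started at a stop, with
$$\Sigma=\Sigma_0/E_{\mathbb Q}\sigma .$$

Finally, take any absolutely continuous initial law. The first collision has a density with respect to $\mu$. By Lemma 1, this density can be approximated in $L^1$ by probability densities depending only on the letters at times $-r,\dots,r$. It suffices to treat these. At the first stop after time $r$, such a density is a function of the preceding blocks. By Theorem C(i), the subsequent stops therefore form the same random walk, from a random starting scatterer. The finite initial part of the trajectory disappears under rescaling. ∎
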